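\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\fa}{{\mathfrak a}}\nc{\fb}{{\mathfrak b}}\nc{\fc}{{\mathfrak c}}
\nc{\fh}{{\mathfrak h}}\nc{\fo}{{\mathfrak o}}
\nc{\cA}{{\mathcal A}}\nc{\cB}{{\mathcal B}}\nc{\cF}{{\mathcal F}}
\nc{\cG}{{\mathcal G}}\nc{\cH}{{\mathcal H}}\nc{\cO}{{\mathcal O}}
\nc{\cS}{{\mathcal S}}\nc{\cT}{{\mathcal T}}\nc{\cZ}{{\mathcal Z}}
\nc{\bbZ}{{\mathbb Z}}\nc{\Gm}{{\mathbb G}_m}\nc{\Ql}{{\bar{\mathbb Q}_\ell}}
\nc{\Fl}{{\mathcal F\!\ell}}\nc{\Gr}{\on{Gr}}\nc{\IC}{\on{IC}}
\nc{\Sat}{\on{Sat}}\nc{\Rep}{\on{Rep}}\nc{\Hom}{\on{Hom}}\nc{\Spec}{\on{Spec}}
\nc{\tr}{\on{tr}}\nc{\gr}{\on{gr}}\nc{\Ad}{\on{Ad}}\nc{\Lie}{\on{Lie}}
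\nc{\SL}{\on{SL}}\nc{\GL}{\on{GL}}\nc{\af}{{\rm af}}
\nc{\LG}{{}^{\rm L}G}\nc{\pH}{{}^p\!H}\nc{\one}{{\mathbf 1}}
\nc{\nF}{{\breve F}}\nc{\git}{/\!\!/}

\begin{document}

\title[Geometric Satake for arbitrary reductive groups]{Special facets and geometric Satake equivalences for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the geometric Satake equivalence of Zhu and Richarz over $\mathbb F_q(\!(t)\!)$ from very special facets of quasi-split groups to all special facets of all connected reductive groups. The Tannakian group is the centralizer in $\hat G^I$ of a principal $\SL_2$ of the dual of a minimal Levi subgroup. Traces of Frobenius recover the Satake isomorphism of Haines and Rostami.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a finite field with $q$ elements, and let $G$ be any connected reductive group over $F=k(\!(t)\!)$. A facet $\fa$ of the building $\mathscr B(G,F)$ determines a parahoric group scheme $\cG_\fa$ and an affine flag variety $\Fl_\fa=LG/L^+\cG_\fa$ over $k$. We write $\Gamma\supset I$ for the Galois group and the inertia group of $F$, and $\LG=\hat G\rtimes\Gamma$ for the $L$-group over $\Ql$.

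Suppose that $\fa$ is \emph{very special}, i.e. that it stays special over all unramified extensions. Then a category of equivariant perverse sheaves on $\Fl_\fa$, with the convolution product $\star$, is equivalent to $\Rep(\hat G^I\rtimes\Gamma)$. This is the main result of Richarz \cite[Theorems C and 4.11]{Ri}; the tamely ramified case is due to Zhu \cite{Zh}. Very special facets exist only in quasi-split groups, and the later versions with integral and motivic coefficients \cite{ALRR}, \cite{vdH} keep this hypothesis.

The Satake isomorphism of Haines and Rostami \cite{HRo}, however, holds for every $G$ and every special facet. Its geometrization is raised in the introduction of \cite{Ri} for the remaining special facets of quasi-split groups, and by Haines \cite{Ha1} for groups which are not quasi-split. We treat all of these cases.

The first difficulty is that convolution no longer preserves perversity. Let $l_\fa$ be the number of positive roots of the reductive quotient of $\cG_\fa\otimes\bar k$, and let $\nu$ be the maximum of $l_\fa$ over the facets of $\mathscr B(G,F)$. We call $m_\fa=\nu-l_\fa$ the \emph{defect} of $\fa$.

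\bigskip\noindent{\bf Theorem A.} \emph{A facet $\fa$ has defect $0$ if and only if, for all $L^+\cG_\fa$-equivariant perverse sheaves $\cA,\cB$ on $\Fl_\fa$ and all $i\neq0$, the trace function of $\pH^i(\cA\star\cB)$ on $\Fl_\fa(k)$ vanishes.}
\bigskip

This is a short consequence of Lusztig's theory of cells. Facets of defect $0$ are special, and in a quasi-split group they are exactly the very special ones. There are also special facets of positive defect, for instance in unramified odd unitary groups. By Theorem A, discarding sheaves with zero trace function cannot make convolution exact for these facets. We truncate it instead.

Let $W$ be the Iwahori-Weyl group of $G$ over $\nF=\bar k(\!(t)\!)$, with its Frobenius automorphism $\sigma$. The simple equivariant perverse sheaves $\IC_w$ on $\Fl_{\fa,\bar k}$ are indexed by the set $W(\fa)\subset W$ of longest double coset representatives. We call $\IC_w$ \emph{negligible} if $a(w)>\nu$, where $a$ is Lusztig's $a$-function. Negligible sheaves never contribute to trace functions. For a geometrically semi-simple $\cA$, let $\cA^\flat$ be the sum of its isotypic components which are not negligible.

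Now let $\fa$ be special, of defect $m$. Then $W(\fa)$ contains exactly one $\sigma$-fixed distinguished involution $d$ with $a(d)=\nu$, cf. Lemma \ref{duflo}. Let $c(d)$ be the intersection of its left and right cells. The \emph{Satake category} $\Sat_\fa$ consists of the equivariant perverse sheaves on $\Fl_{\fa,\bar k}$ with a compatible $\Gamma$-action which, over a finite extension of $F$, are direct sums of the sheaves $\IC_w$ for $w\in c(d)$, normalized to weight $0$. Its product is
\[\cA\odot\cB\;=\;\pH^m(\cA\star\cB)^\flat(\tfrac m2).\]
If $m=0$, then $\IC_d$ is the skyscraper sheaf at the base point, $c(d)$ indexes all simple objects which are not negligible, and $\odot$ is convolution with the negligible summands removed.

On the dual side, let $M$ be a minimal Levi subgroup of $G$ over $F$, and let $\hat M\subset\hat G$ be the corresponding standard Levi subgroup. The pinning of $\hat M$ gives a principal nilpotent element $e$ and a principal homomorphism $\phi\colon\SL_2\to\hat M$. Both are fixed by $\Gamma$. Put
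\[\hat G_\phi\;=\;Z_{\hat G^I}(\phi),\qquad \LG_\phi\;=\;\hat G_\phi\rtimes\Gamma.\]
For $V\in\Rep(\LG)$, let $\Psi_\fa(V)$ be the nearby cycles on $\Fl_\fa$ of the associated sheaf on the affine Grassmannian of $G$, cf. \cite[\S3]{Ri}. We write $\gr_i$ for the graded pieces of the monodromy filtration.

\bigskip\noindent{\bf Theorem B.} \emph{Let $G$ be any connected reductive $F$-group, and let $\fa$ be any special facet.\smallskip\\
i) The pair $(\Sat_\fa,\odot)$ is a semi-simple monoidal category, whose unit $\one$ is a twist of $\IC_d$. The formula
\[V\;\longmapsto\;\bigoplus_{i\in\bbZ}\gr_i\bigl(\Psi_\fa(V)\star\one\bigr)^\flat(\tfrac i2)\]
defines a monoidal functor $\Rep(\LG)\to\Sat_\fa$, which is symmetric for a unique commutativity constraint on $\Sat_\fa$.\smallskip\\
ii) There is an equivalence of tensor categories
\[(\Sat_\fa,\odot)\;\simeq\;(\Rep(\LG_\phi),\otimes)\]
under which this functor is restriction along $\LG_\phi\subset\LG$. The grading by $i$ corresponds to the grading by the diagonal torus of $\SL_2$, and the monodromy operator corresponds to $e$.}
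\bigskip

If $\fa$ is very special, then $\phi$ is trivial, no sheaf is negligible, and we are back at the equivalence of \cite{Ri}. For $G=\GL_n(D)$ with $D$ a central division algebra, $\hat G_\phi=\GL_n$. For the non-split inner forms of the simply connected split groups $E_6$ and $E_7$ one finds $G_2$ and $F_4$. All cases are listed in Appendix \ref{app}.

Let $\Phi\in\Gamma$ be a geometric Frobenius element, and let $\cH_\fa$ be the Hecke algebra of $\cG_\fa(\cO_F)$. The Satake isomorphism of \cite{HRo} is
\[\cS\colon\cH_\fa\;\overset\simeq\longrightarrow\;\Ql[\Lambda_M]^{W_0},\qquad\Lambda_M=X^*(Z(\hat M)^I)^\Phi,\]
where $W_0$ is the relative Weyl group over $F$. Its values are functions on $Z(\hat M)^I\subset\hat G_\phi$. Each $\cA\in\Sat_\fa$ has a trace function $\tau_\cA\in\cH_\fa$, normalized by a sign as in \S\ref{traces}.

\bigskip\noindent{\bf Theorem C.} \emph{Let $\cA\in\Sat_\fa$ correspond to $E\in\Rep(\LG_\phi)$. Then for all $z\in Z(\hat M)^I$,
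\[\cS(\tau_\cA)(z)\;=\;\tr(z\Phi\,|\,E^I)\cdot\cS(\tau_\one)(z).\]
The function $\tau_\one$ is not a zero divisor, and it is the unit of $\cH_\fa$ if $\fa$ has defect $0$. The assignment $\cA\mapsto\tau_\cA/\tau_\one$ induces an isomorphism of algebras $\cO(\hat G_\phi\Phi)^{\hat G_\phi}\simeq\cH_\fa$.}
\bigskip

Truncated convolution was introduced by Lusztig \cite{Lu1}. For split groups over $\bar k(\!(t)\!)$, Bezrukavnikov \cite{Be} and Bezrukavnikov-Ostrik \cite{BO} described the resulting categories by centralizers of nilpotent elements. We use the Tannakian method of \cite{Be}, and the consequences of \cite{Be}, \cite{BO} for affine Hecke algebras. We also use the very special case \cite{Ri} and the test function theorem of Haines and Richarz \cite{HRi} as inputs. On the level of functions, spherical Kazhdan-Lusztig bases with unequal parameters were related to Weyl characters by Knop \cite{Kn}; see also \cite{Ha2}. Theorem B may be compared with Nadler's equivalence for real groups \cite{Na}.

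The new steps concern Frobenius. Nearby cycles generate a Tannakian category, whose group is a subgroup of $\hat G^I$ centralizing the monodromy $N$. Traces of Frobenius show that the Frobenius classes of this group have the same closure as Haines' Satake parameters of $G$. At a general common class, $N$ and $e$ both lie in the open orbit of one prehomogeneous vector space, so they are conjugate. This determines the group, and then the Galois descent and the trace formula. In contrast to \cite{Ri}, the fiber functor is obtained abstractly. Global cohomology does not vanish on negligible sheaves.

The paper is organized as follows. In \S1 we discuss cells and prove Theorem A. In \S2 we extend the nearby cycles functor to $\Rep(\hat G^I)$ and compute its traces. Theorem B is proved in \S3, and Theorem C in \S4. Appendix \ref{app} contains two lemmas on centralizers.

\medskip\noindent{\bf Notation.} We fix a prime $\ell\nmid q$, a square root $q^{1/2}\in\Ql$, and a trivialization of $\bbZ_\ell(1)$. Representations are algebraic and finite dimensional. Put $H=\hat G^I$, $\fh=\Lie H$ and $C=Z(\hat M)^I$. Let $\tilde H$ be the semi-direct product of $H$ with the finite cyclic group of automorphisms generated by $\Phi$. For $\psi\colon\SL_2\to H$ and a scalar $z$ we abbreviate $\psi(\on{diag}(z,z^{-1}))$ to $\psi(z)$. If $E\in\Rep(H)$, then $E_i^\psi$ is the subspace on which $\psi(z)$ acts by $z^{-i}$.

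\section{Cells and special facets}

In \S1.1 and \S1.2 we recall the relation between perverse sheaves and cells. In \S1.3 we determine the cells seen by Frobenius and prove Theorem A.

\subsection{Trace functions}\label{traces}
Fix an alcove $\fc$ of $\mathscr B(G,F)$. We only consider facets in its closure, and we use the same letters for the facets of $\mathscr B(G,\nF)$ containing them. Then $W=W_\af\rtimes\Omega$ has a length function $l$, which is preserved by $\sigma$. The group $W_\af^\sigma$ is the affine Weyl group over $F$, and the Iwahori-Hecke algebra of $G(F)$ has the parameters $q^{l(s)}$, cf. \cite{Ri2}, \cite{Ti}. A facet $\fa$ of $\mathscr B(G,F)$ corresponds to a finite $\sigma$-stable standard parabolic subgroup $W_\fa$, whose longest element $w_\fa$ has length $l_\fa$.

The group $H$ is reductive with center $Z(H)=Z(\hat G)^I$, and $W$ is the extended affine Weyl group of its root datum, with translation subgroup $X^*(\hat T^I)$ and $\Omega=X^*(Z(H))$, cf. \cite{Ha1}, \cite{Ha2}. Moreover
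\begin{equation}\label{conn}
H=H^\circ\cdot Z(H),\qquad C=C^\circ\cdot Z(H).
\end{equation}
Indeed, $\hat T^I$ meets every component of $H$. The group $I$ permutes a basis of the character lattices of $\hat T/Z(\hat G)$ and $Z(\hat M)/Z(\hat G)$, so these tori have connected groups of fixed points.

Let $\epsilon$ be the character $\mu\mapsto(-1)^{\langle2\rho,\mu\rangle}$ of $\Omega=\pi_0(LG_{\bar k})$, viewed also as a character of $W$. For an equivariant Weil complex $\cA$ on $\Fl_\fa$ put
\[\tau_\cA(x)=\epsilon(x)\sum_i(-1)^i\tr(\Phi\,|\,H^i(\cA_{\bar x})),\qquad x\in\Fl_\fa(k).\]
If $\cA$ carries an action of $\Gamma$ in which $I$ acts through a finite quotient, put $\tau_\cA=\tau_{\cA^I}$. On Weil complexes, $\tau$ is additive and turns $\star$ into the product of $\cH_\fa$. The functions $\tau_{\IC_w}$ for the $\sigma$-fixed $w\in W(\fa)$ form a basis of $\cH_\fa$. A simple perverse Weil sheaf which is not geometrically simple is induced from a proper extension of $k$. Hence $\tau_\cA=0$ if no geometric constituent of $\cA$ is fixed by $\sigma$.

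\subsection{Cells}\label{cells}
Let $C'_w$ be the Kazhdan-Lusztig basis of the Hecke algebra of $W$ over $\bbZ[v^{\pm1}]$, with structure constants $h_{x,y,z}$. Put $b_w=\epsilon(w)(-1)^{l(w)}C'_w$. If $\sigma$ acts trivially on $W$, then
\begin{equation}\label{KL}
\tau_{\IC_w}=(-v)^{l_\fa}\,b_w\big|_{v=q^{1/2}}.
\end{equation}
This is the theorem of Kazhdan and Lusztig \cite{KL}. Its usual proof by Demazure resolutions applies to all affine flag varieties.

Apply \eqref{KL} over all sufficiently divisible extensions of $k$, and use purity. It follows that the multiplicity of $\IC_z$ in $\pH^i(\IC_x\star\IC_y)$ is the coefficient of $v^i$ in $h_{x,y,z}/h_{w_\fa,w_\fa,w_\fa}$, where the denominator is monic of degree $l_\fa$. It also follows that, after the twist $(\frac i2)$, the Frobenius eigenvalues on the multiplicity space are roots of unity.

We need the following facts, cf. \cite[Ch. 8, 13--15, 18]{Lu2}. Here the $a$-function is extended from $W_\af$ to $W$ by $\Omega$-invariance, and left cells are stable under left multiplication by $\Omega$.\smallskip\\
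a) The Laurent polynomial $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$ and has degree $\leq a(z)$. If it is non-zero, then $a(z)\geq a(y)$, with equality only if $z\sim_Ly$. Likewise $a(z)\geq a(x)$, with equality only if $z\sim_Rx$.\smallskip\\
b) The $a$-function and the right descent set are constant on left cells, and $a(w)=a(w^{-1})$. Each left cell contains exactly one distinguished involution. The element $w_\fa$ is distinguished, and $a(w_\fa)=l_\fa$.\smallskip\\
c) Let $d$ be a distinguished involution. The coefficients of $v^{a(d)}$ in the $h_{x,y,z}$ are the structure constants of a ring $J_d=\bigoplus_{w\in c(d)}\bbZ t_w$ with unit $t_d$.\smallskip

In particular, $\IC_z$ can occur in $\pH^i(\IC_x\star\IC_y)$ only if
\begin{equation}\label{bound}
|i|\leq a(z)-l_\fa.
\end{equation}

\subsection{Cells fixed by Frobenius}

\begin{lem}\label{duflo} Let $\fa$ be a facet of $\mathscr B(G,F)$.\smallskip\\
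i) Every $\sigma$-fixed $w\in W$ satisfies $a(w)\leq\nu$.\smallskip\\
ii) There is a $\sigma$-fixed distinguished involution $d\in W(\fa)$ with $a(d)=\nu$.\smallskip\\
iii) If $\fa$ is special, then $d$ is unique, and $c(d)$ contains every $\sigma$-fixed $w\in W(\fa)$ with $a(w)=\nu$.\smallskip\\
iv) If $\fa$ has defect $0$, then it is special, $d=w_\fa$, and $c(d)=\{w\in W(\fa)\,|\,a(w)\leq\nu\}$.
\end{lem}
\begin{proof}
Consider $W_\af^\sigma$ with the weight function $l$; anisotropic factors of $G$ do not contribute to it. By \cite[Ch. 16]{Lu2}, its $a$-function and its distinguished involutions are obtained from those of $W_\af$ by restriction, and its cells satisfy Lusztig's properties P1--P15. By \cite{Br}, \cite{Xi}, its $a$-function is bounded by $\nu$, and the elements with $a=\nu$ form a single two-sided cell. This gives i).

For ii), let $\fb$ have defect $0$, and let $x$ be the longest element of $w_\fb W_\fa$. It is $\sigma$-fixed, and $a(x)\geq a(w_\fb)=\nu$ by a). The distinguished involution in the left cell of $x$ has the required properties, by i) and b).

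Let $\fa$ be special, and let $d,d'$ be as in ii). We work in the generic Hecke algebra of $(W_\af^\sigma,l)$. As $d$ and $d'$ lie in one two-sided cell, there is an $x\in W_\af^\sigma$ with $d\sim_Rx\sim_Ld'$, cf. \cite[18.4]{Lu2}. Then $h_{d,x,x}\neq0$, and $x\in W(\fa)$. Let $n\equiv1$ modulo the order of $\sigma$. At $v=q^{n/2}$, the basis elements indexed by $d$ and $x$ lie in a special parahoric Hecke algebra over the unramified extension of degree $n$. That algebra is commutative by \cite{HRo}. So the two elements commute for generic $v$, and $h_{x,d,x}\neq0$. Thus $x\sim_Ld$, and $d=d'$. If $w$ is as in iii), then the distinguished involutions in the left cells of $w$ and $w^{-1}$ satisfy ii). Both equal $d$, and so $w\in c(d)$.

For iv), note that $l_\fa$ is the sum of the weights of the walls through $\fa$. Some special vertex lies on a wall of maximal weight in every direction, cf. \cite{Br}. So a facet of defect $0$ lies on a wall in every direction. The remaining assertions follow from a) and b), because $h_{w,w_\fa,w}$ and $h_{w_\fa,w,w}$ are non-zero for $w\in W(\fa)$.
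\end{proof}

\begin{proof}[Proof of Theorem A]
Let $m_\fa=0$ and $i\neq0$. By \eqref{bound} and d\'evissage, all constituents of $\pH^i(\cA\star\cB)$ are negligible. None of them is $\sigma$-fixed, by Lemma \ref{duflo} i), so the trace function vanishes. Now let $m_\fa>0$, and take $d$ as in Lemma \ref{duflo} ii). By a) and c), the sheaf $\pH^{m_\fa}(\IC_d\star\IC_d)^\flat$ is a twist of $\IC_d$. Its trace function is not zero.
\end{proof}

\section{Nearby cycles}

In \S2.1 and \S2.2 we construct a central functor on $\Rep(H)$. We compute its traces in \S2.3 and its constituents in \S2.4.

\subsection{Centrality}
Let $\fb$ be a facet of $\mathscr B(G,\nF)$ in the closure of $\fc$. For $V\in\Rep(\hat G)$, let $\cA_V$ be the corresponding sheaf on $\Gr_{G,\bar F}$, and let $\Psi_\fb(V)$ be its nearby cycles. For $V\in\Rep(\LG)$, the sheaf $\cA_V$ descends to $F$ and is normalized to weight $0$, cf. \cite[Theorem 4.5]{Ri}.

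The next proposition is due to Gaitsgory for split groups, cf. \cite{Ga} and his appendix to \cite{Be}; see \cite{Zh}, \cite{ALWY}, \cite{Ci} for other settings. We include the argument because we need it for wildly ramified groups and all facets.

\begin{prop}\label{central}
i) The functor $\Psi_\fb$ is monoidal.\smallskip\\
ii) For equivariant complexes $\cF$ there are natural isomorphisms $\beta_{V,\cF}\colon\Psi_\fb(V)\star\cF\simeq\cF\star\Psi_\fb(V)$, compatible with products in $V$ and in $\cF$. For $\cF=\Psi_\fb(V')$ this is the image of the flip $V\otimes V'\simeq V'\otimes V$.\smallskip\\
iii) If $\cF$ is perverse, then so is $\Psi_\fb(V)\star\cF$. If moreover $\cF$ is pure of weight $0$, then $\gr_i(\Psi_\fb(V)\star\cF)$ is pure of weight $i$, hence geometrically semi-simple.\smallskip\\
iv) Let $\delta$ be the skyscraper sheaf at the base point of $\Fl_\fb$, regarded as $L^+\cG_\fc$-equivariant. Then $\Psi_\fc(V)\star\delta\simeq\delta\star\Psi_\fb(V)$, compatibly with products in $V$.\smallskip\\
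These isomorphisms are Galois equivariant over any unramified extension over which $\fb$ is defined.
\end{prop}
\begin{proof}
Extend $\cG_\fb$ to a pointed curve $(X,x)$ as in \cite[\S2]{Ri}. Its Beilinson-Drinfeld Grassmannian is ind-proper by \cite[Theorem 1.19]{Ri}, and hence so are the convolution Grassmannians over $X^n$. Let $\bar S$ be the spectrum of the integral closure of $\cO_F$ in an algebraic closure of $F$.

We use two results on universally locally acyclic (ULA) complexes \cite[Theorems 1.7 and 1.10]{HS}. Over $\bar S$, restriction is an equivalence from ULA complexes to constructible complexes on the generic fiber, and the special fiber of the extension is the complex of nearby cycles. Over a normal integral base, restriction to the generic fiber is fully faithful on fiberwise perverse ULA complexes.

Twisted products and proper direct images preserve the ULA property. So over $\bar S$ we may construct isomorphisms and check identities in the generic fiber. This proves i). It also proves iv), since $\delta$ extends to the unit section and the generic fiber does not depend on the facet.

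Next place $\cF$ at $x$, and $\cA_V$ at a point moving in $\bar S$. In either order the convolution is ULA, with generic fiber $\cA_V\boxtimes\cF$ on $\Gr_G\times\Fl_\fb$. This gives $\beta$ and its compatibility with products. It also exhibits $\Psi_\fb(V)\star\cF$ as the nearby cycles of $\cA_V\boxtimes\cF$. Thus iii) follows from the $t$-exactness of nearby cycles and Gabber's theorem \cite[5.1.2]{BB}.

Finally, convolve the extensions of $\cA_V$ and $\cA_{V'}$ in both orders over the normal integral scheme $\bar S\times_{\bar k}\bar S$. The results are ULA, fiberwise perverse and generically isomorphic. So the isomorphism extends uniquely. On $\bar S\times\{x\}$ it is the one defining $\beta_{V,\Psi_\fb(V')}$, and on the diagonal it extends the fusion constraint. The two therefore agree over the closed point. As usual, the flip differs from the fusion constraint by a sign on pairs of components with $\epsilon=-1$, and we modify $\beta$ by the same sign.
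\end{proof}

\subsection{Extension to the inertia invariants}
For $V\in\Rep(\LG)$, an element $\gamma\in I$ acts on $\Psi_\fb(V)$ by $r(\gamma)\exp(t_\ell(\gamma)N)$. Here $N$ is the monodromy operator, and $r$ is an action with open kernel which commutes with $N$. The following construction is a variant of the de-equivariantization in \cite{AB}. For tamely ramified groups, compare \cite{Ci}.

\begin{prop}\label{extension}
The functor $\Psi_\fb$ factors through a monoidal functor on $\Rep(H)$, again denoted $\Psi_\fb$, with the following properties.\smallskip\\
i) For $V\in\Rep(\LG)$ and $\gamma\in I$, it sends the $H$-linear map $\gamma\colon V\to V$ to $r(\gamma)$.\smallskip\\
ii) Proposition \ref{central} remains true, and $N$ is a tensor derivation. If $\fb$ is $\sigma$-stable, the functor is $\Phi$-equivariant.\smallskip\\
iii) If $V,V'\in\Rep(\LG)$ and $f\colon V\to V'$ is $H$-linear, then $\Psi_\fb(f)$ induces $f$ on global cohomology.
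\end{prop}
\begin{proof}
By Proposition \ref{central} ii), the objects $\Psi_\fb(V)$ form a symmetric monoidal full subcategory. Hence
\[B_\fb=\Hom\bigl(\Psi_\fb(\Ql),\Psi_\fb(\cO(\hat G))\bigr)\]
is a commutative $\hat G$-algebra with $B_\fb^{\hat G}=\Ql$. By duality,
\begin{equation}\label{deeq}
\Hom(\Psi_\fb(V),\Psi_\fb(V'))=(\Hom(V,V')\otimes B_\fb)^{\hat G},
\end{equation}
compatibly with composition and tensor products. Let $\bar I$ be a sufficiently large finite quotient of $I$. Through \eqref{deeq}, the tensor automorphisms $r(\gamma)$ define a cocycle $\bar I\to\hat G(B_\fb)$. This is a $\hat G$-equivariant morphism
\[\Spec B_\fb\longrightarrow Z^1(\bar I,\hat G).\]
As $\bar I$ is finite and the characteristic is $0$, the target is, as a scheme, a finite disjoint union of $\hat G$-orbits. Since $B_\fb^{\hat G}$ is a field, the morphism lands in one orbit.

Proposition \ref{central} iv) gives homomorphisms $B_\fc\to B_\fb$ compatible with the cocycles. So this orbit does not depend on $\fb$. Let $\fo$ be a special facet over $\nF$. By \cite[Theorem 4.11]{Ri}, global cohomology identifies $\Psi_\fo$ with restriction to $H$, and $r(\gamma)$ with $\gamma$. Hence the orbit is that of the trivial cocycle, namely $\hat G/H$, and $B_\fo=\cO(\hat G/H)$.

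We obtain homomorphisms $\cO(\hat G/H)\to B_\fb$. By \eqref{deeq} they define $\Psi_\fb(f)$ for all $H$-linear maps $f$, and i) holds. Passing to direct summands extends the functor to $\Rep(H)$. The algebra $\cO(\hat G/H)$ is generated by the matrix coefficients of the cocycle. So all $H$-linear maps are obtained from $\hat G$-linear maps and the maps $\gamma$ by sums, compositions and tensor products. On these generators the compatibilities in ii) are clear. Part iii) holds for $\fo$. It follows for $\fc$, and then for all $\fb$, because direct image along $\Fl_\fc\to\Fl_\fb$ preserves global cohomology.
\end{proof}

\subsection{Traces of Frobenius}
Let $\fa$ be any facet of $\mathscr B(G,F)$. The Bernstein isomorphism identifies the center of $\cH_\fa$ with $\Ql[\Lambda_M]^{W_0}\subset\cO(C)$. For special $\fa$ it is the Satake isomorphism, and we denote it by $\cS$ in general. The Kottwitz map is normalized as in \cite{HRi}. The Satake parameter attached to $z\in C$ in \cite{Ha1} is the class of $z\phi(q^{-1/2})\Phi$.

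\begin{thm}[Haines-Richarz \cite{HRi}]\label{testfn}
For $V\in\Rep(\LG)$, the semi-simple trace of Frobenius on $\Psi_\fa(V)$, multiplied by $\epsilon$, is the central element of $\cH_\fa$ with Bernstein transform $z\mapsto\tr(z\phi(q^{-1/2})\Phi\,|\,V^I)$.
\end{thm}

By Proposition \ref{extension} i), this function is $\tau_{\Psi_\fa(V^I)}$. The characters of the representations $V^I$ need not span $R=\cO(H\Phi)^H$, so we need an extension of the theorem.

\begin{prop}\label{trace}
Let $E$ be a representation of $H\rtimes\Phi^\bbZ$. Then $\tau_{\Psi_\fa(E)}$ is central, and
\[\cS(\tau_{\Psi_\fa(E)})(z)=\tr(z\phi(q^{-1/2})\Phi\,|\,E),\qquad z\in C.\]
\end{prop}
\begin{proof}
Centrality follows from $\beta$. Representations induced from $H\rtimes\Phi^{n\bbZ}$ with $n>1$ give induced Weil sheaves, and unramified twists scale both sides alike. Hence $\tau_{\Psi_\fa(E)}$ depends only on the character of $E$ on $H\Phi$. We obtain an algebra homomorphism $R\to\cO(C)$, i.e. a morphism $\theta\colon C\to H\Phi\git H$. We must show that it equals $\theta_0\colon z\mapsto[z\phi(q^{-1/2})\Phi]$.

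Let $\Gamma$ act on $\hat G$ through a finite quotient of the form $\bar I\rtimes\langle\Phi\rangle$. If $V$ is induced from a representation $V_1$ of $\hat G\rtimes\langle\Phi\rangle$, then $V^I\simeq V_1$ over $H\rtimes\langle\Phi\rangle$. By Theorem \ref{testfn}, the morphisms $\theta$ and $\theta_0$ therefore agree after composition with
\[\pi\colon H\Phi\git H\longrightarrow\hat G\Phi\git\hat G.\]

Let $z_0=(2\rho-2\rho_M)(q^{-1/2})\in C^\circ$. It corresponds to the trivial representation of $G(F)$, so $\cS(f)(z_0)$ is the sum of $f$ over $\Fl_\fa(k)$. The Lefschetz trace formula and Proposition \ref{extension} iii) give
\[\cS(\tau_{\Psi_\fa(E)})(z_0)=\tr(g\,|\,E),\qquad g=2\rho(q^{1/2})\Phi.\]
The element $g$ is $H$-conjugate to $2\rho(q^{-1/2})\Phi$. Thus $\theta(z_0)=[g]=\theta_0(z_0)$.

The centralizers of $g$ in $H$ and in $\hat G$ are the diagonalizable groups $\hat T^\Gamma\subset\hat T^\Phi$. By Luna's slice theorem, this inclusion is an \'etale local model of $\pi$ at $[g]$. So $\pi$ is unramified at $[g]$. It follows that $\theta=\theta_0$ near $z_0$, and hence on $C^\circ$. Finally, both morphisms are $Z(H)$-equivariant, because $\Psi_\fa(E)$ is supported on the components given by the characters of $Z(H)$ in $E$. We conclude by \eqref{conn}.
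\end{proof}

\subsection{Multiplicities}
For $E\in\Rep(H)$, let $z_E=\sum_\lambda\dim(E_\lambda)\theta_\lambda$ be Bernstein's central element in the generic Hecke algebra of $W$.

\begin{thm}[Bezrukavnikov \cite{Be}, Bezrukavnikov-Ostrik \cite{BO}]\label{BO}
Let $d$ be a distinguished involution. There are a homomorphism $\phi_d\colon\SL_2\to H$, a subgroup $Z_d\supset Z(H)$ of finite index in $Z_H(\phi_d)$, and an injective ring homomorphism $\iota\colon K_0(\Rep Z_d)\to J_d$ taking irreducible representations to basis elements, with the following properties.\smallskip\\
i) For $w\in c(d)$, the coefficient of $v^ib_w$ in $z_Eb_d$ equals the coefficient of $t_w$ in $\iota(E_i^{\phi_d})$.\smallskip\\
ii) If $Z_d=Z_H(\phi_d)$, then $\iota$ is bijective.
\end{thm}

In these references, the category of a two-sided cell is identified with equivariant sheaves on the square of a finite $Z_H(\phi_d)$-set of centrally extended points. Central sheaves act by restricted representations. The group $Z_d$ is a stabilizer in the orbit attached to $d$, and $\iota$ is the inclusion of the sheaves on the diagonal. The theorem is the resulting statement on Grothendieck groups.

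The references treat split groups, but the theorem only involves $W$ and $H$. To obtain our case, let $H'$ be the simply connected cover of the derived group of $H^\circ$, with extended affine Weyl group $W'=W_\af\rtimes\Omega'$. Then $W=W'\times_{\Omega'}\Omega$, and $H=(H'\times Z(H))/Z(H')$ by \eqref{conn}. All objects in the theorem for $H'$ are graded by $\Omega'$, and those for $H$ are their pullbacks along $\Omega\to\Omega'$.

\begin{cor}\label{mult}
Let $d\in W(\fa)$ be distinguished, let $w\in c(d)$, and let $E\in\Rep(H)$. The multiplicity of $\IC_w$ in $\gr_i(\Psi_\fa(E)\star\IC_d)$ is the coefficient of $t_w$ in $\iota(E_i^{\phi_d})$. If $n$ is sufficiently divisible and $\Phi^n$ acts trivially on $E$, then $q^{ni/2}$ is the only eigenvalue of $\Phi^n$ on the multiplicity space.
\end{cor}
\begin{proof}
Work over the unramified extension of degree $n$, where $\sigma^n$ is trivial and $G$ is quasi-split. By Proposition \ref{trace} and \eqref{KL}, the trace function of $\Psi_\fa(E)\star\IC_d$ is $(-v)^{l_\fa}z_Eb_d$ at $v=q^{n/2}$. The same holds for all multiples of $n$. Together with Theorem \ref{BO} i), this determines the eigenvalues of $\Phi^n$ on the sum over $i$ of the multiplicity spaces. Proposition \ref{central} iii) separates the summands by weight.
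\end{proof}

\section{Satake categories}

From now on $\fa$ is special of defect $m$, the element $d$ is as in Lemma \ref{duflo}, and $\Psi=\Psi_\fa$. In \S3.1 we construct a Tannakian category. We compute its monodromy in \S3.2 and \S3.3, and prove Theorem B in \S3.4.

\subsection{The category generated by nearby cycles}
Consider the equivariant perverse sheaves on $\Fl_{\fa,\bar k}$ all of whose constituents have $a(w)\geq\nu$. Let $\bar P$ be the Serre quotient of this category by the negligible sheaves. By \S\ref{cells} a) and \eqref{bound}, the formula $\cA\odot\cB=\pH^m(\cA\star\cB)(\frac m2)$ defines an associative right exact product on $\bar P$. On the simple objects indexed by $c(d)$ it induces the product of $J_d$.

By \S\ref{cells}, we have $\IC_d\odot\IC_d\simeq\IC_d\otimes\chi$ for an unramified character $\chi$ of finite order. Put $\one=\IC_d\otimes\chi^{-1}$, and fix an isomorphism of Weil sheaves $\one\odot\one\simeq\one$. For $E\in\Rep(H)$ put
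\[\cZ(E)=\Psi(E)\star\one\;\in\;\bar P.\]
By centrality and \S\ref{cells} a), its constituents are indexed by $c(d)$. Corollary \ref{mult} gives
\begin{equation}\label{class}
[\gr_i\cZ(E)]=\iota(E_i^{\phi_d})\quad\text{in }J_d.
\end{equation}
Let $\cT\subset\bar P$ be the full subcategory of subquotients of the objects $\cZ(E)$. The next lemma follows \cite{Be}.

\begin{lem}\label{tannaka}
The pair $(\cT,\odot)$ is a monoidal category with unit $\one$. There are a closed subgroup $Q\subset H$ and a monoidal equivalence $\cT\simeq\Rep(Q)$ under which $\cZ$ is restriction.
\end{lem}
\begin{proof}
Proposition \ref{central} gives $\cZ(E)\odot\cZ(E')\simeq\cZ(E\otimes E')$. For $\cA,\cB\in\cT$ put $\Delta(\cA,\cB)=[\cA][\cB]-[\cA\odot\cB]\in J_d$. If $\cA'\subset\cA$, right exactness gives
\[\Delta(\cA,\cB)=\Delta(\cA',\cB)+\Delta(\cA/\cA',\cB)+[\ker(\cA'\odot\cB\to\cA\odot\cB)],\]
and similarly in $\cB$. As $\Delta$ vanishes on simple objects, its coefficients are always non-negative. It vanishes on $(\cZ(E),\cZ(E'))$ by \eqref{class}, because $\iota$ is a ring homomorphism. Hence it vanishes on all subquotients, and so do the kernels above. Thus $\odot$ is exact on $\cT$ and preserves $\cT$.

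To see that $\one$ is a unit, we must show that the functors $\one\odot(-)$ and $(-)\odot\one$ are equivalences. The subquotients of sums of copies of one $\cZ(E)$ form the module category of a finite dimensional basic algebra $B$, for which $\cZ(E)$ is a faithful module. Either functor is exact, and fixes $\cZ(E)$ and every simple object up to isomorphism. So it is restriction along an algebra endomorphism of $B$. This endomorphism is injective because $\cZ(E)$ is faithful, and hence bijective.

By Propositions \ref{central} and \ref{extension}, the isomorphisms
\[\cZ(E)\odot\cA\simeq\Psi(E)\star\cA\simeq\cA\star\Psi(E)\simeq\cA\odot\cZ(E)\]
make $\cZ$ a central functor, compatibly with the flip. Now apply \cite[Proposition 1]{Be}. It concerns an abelian monoidal category over $\Ql$ with exact product, simple unit and finite dimensional Hom spaces, and an exact central functor to it from $\Rep(H)$ whose subquotients exhaust the category. It states that such a functor is restriction to a closed subgroup.
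\end{proof}

The derivation $N$ becomes a nilpotent element $N\in\fh$ centralized by $Q$. Frobenius acts on $\cT$ by a monoidal autoequivalence. It preserves the commutativity constraint on the objects $\cZ(E)$, and hence on their subquotients. So it carries the fiber functor to an isomorphic one. Evaluating such an isomorphism on the $\cZ(E)$ gives an element $y\in H\Phi$ which normalizes $Q$. The Frobenius equivariant objects of $\cT$ are then the representations of $Q\cdot y^\bbZ\subset H\rtimes\Phi^\bbZ$, and $\cZ$ is again restriction. The usual relation between Frobenius and monodromy reads $\Ad(y)N=q^{-1}N$.

\subsection{Frobenius classes}
Let $K\subset\tilde H$ be the Zariski closure of the group generated by $Q$ and $y$. Then $Q$ is normal in $K$, and $K/Q$ is commutative. Choose a Levi decomposition $K=U\rtimes K_0$. The group $L=Q\cap K_0$ is a Levi factor of $Q$, and $Q\cap U$ is the unipotent radical of $Q$.

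The group $K_0$ is reductive and stabilizes $\Ql\cdot N$. By the theorems of Jacobson-Morozov and Kostant, there is a homomorphism $\psi\colon\SL_2\to H$ attached to $N$ with $K_0\subset Z_{\tilde H}(\psi)\cdot\psi(\Gm)$. Then $L$ centralizes $\psi$, and
\[y=u\cdot x\cdot\psi(q^{-1/2}),\]
where $u\in U$, and $x\in H\Phi$ centralizes $\psi$ and normalizes $L$. As representations of $L$ we have
\begin{equation}\label{grpsi}
\gr_i\cZ(E)=E_i^\psi.
\end{equation}

\begin{lem}\label{torsion}
The elements of finite order are Zariski dense in $Lx$.
\end{lem}
\begin{proof}
Let $K_1$ be the Zariski closure of the group generated by $L$ and $x$. It is normal in the reductive group $K_0\cdot\psi(\Gm)$, so $K_1/L$ is diagonalizable. Let $E\in\Rep(\tilde H)$. By Corollary \ref{mult}, the eigenvalues of $y$ on $\Hom(\one,\gr_i\cZ(E))$ are $q^{i/2}$ times roots of unity. Hence the eigenvalues of $x$ on $E^L$ are roots of unity. Every character of $K_1/L$ occurs in some $E^L$, so $K_1/L$ is finite. Thus $Lx$ is a union of components of a reductive group, and elements of finite order are dense in each component.
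\end{proof}

Put $R_L=\cO(Lx)^L$. We make $R_L$ and $\cO(C)$ into algebras over $R=\cO(H\Phi)^H$ through the morphisms
\begin{equation}\label{twomaps}
\begin{aligned}
Lx&\longrightarrow H\Phi\git H,&\qquad g&\longmapsto[g\,\psi(q^{-1/2})],\\
C&\longrightarrow H\Phi\git H,&z&\longmapsto[z\Phi\,\phi(q^{-1/2})].
\end{aligned}
\end{equation}
A Frobenius equivariant object $\cA$ of $\cT$ has a character $\chi_\cA\in R_L$, given by $\chi_\cA(gx)=\tr(gy\,|\,\cA)$ for $g\in L$. It also has a well defined trace function $\tau_\cA$, because no negligible sheaf is $\sigma$-fixed.

\begin{lem}\label{linear}
There is an injective $R$-linear map $T\colon R_L\to\cO(C)$ with $T(\chi_\cA)=\cS(\tau_\cA)$. The element $T(1)=\cS(\tau_\one)$ is not a zero divisor. In particular, the images of the two morphisms \eqref{twomaps} have the same closure $Y$.
\end{lem}
\begin{proof}
Both $\chi_\cA$ and $\tau_\cA$ are additive. They vanish on simple objects which are not geometrically simple, and unramified twists scale them alike. Choose a Weil structure on each $\sigma$-fixed $\IC_w$ in $\cT$. The characters of these objects form a basis of $R_L$ by the Peter-Weyl theorem, and their trace functions are linearly independent. This defines an injective map $T$. It is $R$-linear by Proposition \ref{trace}, since $\cZ(E)\odot\cA\simeq\Psi(E)\star\cA$.

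As $d\in W_\af$, the non-zero element $\cS(\tau_\one)$ lies in the group algebra of the translation lattice of $W_\af^\sigma$. This algebra is a domain, and $\cO(C)$ is free over it. So $T(1)$ is not a zero divisor. Consequently $R\to R_L$ and $R\to\cO(C)$ have the same kernel.
\end{proof}

\subsection{The monodromy}

\begin{prop}\label{monodromy}
The homomorphisms $\psi$, $\phi$ and $\phi_d$ are conjugate under $H$.
\end{prop}
\begin{proof}
We use the notion of a generic element from Appendix \ref{app}. It is an open condition, and it holds for elements of finite order. So the generic elements are dense in $C\Phi$, and also in $Lx$ by Lemma \ref{torsion}. By Lemma \ref{linear}, their images under \eqref{twomaps} are dense constructible subsets of $Y$. These subsets meet. Hence there are generic semi-simple elements $g\in Lx$ and $z\Phi\in C\Phi$ such that $g\psi(q^{-1/2})$ and $z\Phi\phi(q^{-1/2})$ are $H$-conjugate. By Lemma \ref{conjugacy}, $\psi$ is conjugate to $\phi$.

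By \eqref{class}, the simple objects of $\cT$ correspond to the basis elements in the image of $\iota$. So we have a ring isomorphism
\begin{equation}\label{based}
K_0(\Rep L)\simeq K_0(\Rep Z_d)
\end{equation}
which preserves irreducible representations. By \eqref{class} and \eqref{grpsi}, it sends $E_i^\psi$ to $E_i^{\phi_d}$.

It also preserves dimensions. Indeed, let $V$ be a representation of a reductive group. The irreducible summands of $V^{\otimes n}$ have dimension bounded by a polynomial in $n$, so $\dim V=\lim_n\on{length}(V^{\otimes n})^{1/n}$. Therefore $\psi|_{\Gm}$ and $\phi_d|_{\Gm}$ have the same weights on every $E$, and are conjugate. By Mal'cev's theorem, so are $\psi$ and $\phi_d$.
\end{proof}

After conjugating the fiber functor by an element of $H$, we may assume that $\psi=\phi$ and $N=e$.

\begin{prop}\label{group}
i) We have $L=\hat G_\phi$, and $\cT$ contains $\IC_w$ for all $w\in c(d)$.\smallskip\\
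ii) The coset $Qy$ contains $\phi(q^{-1/2})\Phi$.
\end{prop}
\begin{proof}
By Proposition \ref{monodromy} and Lemma \ref{connected}, the center $Z(H)$ meets every component of $Z_H(\phi_d)$. Hence $Z_d=Z_H(\phi_d)$, and $\iota$ is bijective by Theorem \ref{BO} ii). This shows that $\cT$ contains all $\IC_w$ for $w\in c(d)$. Now $L\subset\hat G_\phi$ are reductive subgroups of $H$. By \eqref{based}, their invariants in every $E\in\Rep(H)$ have the same dimension. So they are equal, which proves i).

The unipotent group $U$ centralizes $e$, and it is normalized by the Levi factor $L$ of $Z_H(e)$. So it lies in the unipotent radical of $Z_H(e)$, whose Lie algebra has strictly positive weights under $\phi(\Gm)$. Next, $x$ and $\Phi$ both centralize $\phi$, so $x\in L\Phi$. Hence $s=\phi(q^{-1/2})\Phi$ lies in $K_0$. As $\Phi$ has finite order in $\tilde H$, the element $s$ has no eigenvalue $1$ on $\Lie U$. But it acts trivially on the commutative group $K/Q$. Therefore $U\subset Q$, and $s\in Qy$.
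\end{proof}

\subsection{Galois descent}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{group}, we may take $y=\phi(q^{-1/2})\Phi$ and $x=\Phi$. The semi-simple objects of $\cT$ are the sums of the $\IC_w$ for $w\in c(d)$. They form the tensor subcategory $\Rep(\hat G_\phi)$ of $\Rep(Q)$. The element $y$ acts on $\hat G_\phi$ as $\Phi$ does. So these objects, equipped with a Weil structure, form the category $\Rep(\hat G_\phi\rtimes\Phi^\bbZ)$, where $\Phi$ acts through $y$.

The inertia group acts trivially on both $\Fl_{\fa,\bar k}$ and $\hat G_\phi$. Adding on both sides an action of $I$ with open kernel, compatible with $\Phi$, we obtain the representations of $\hat G_\phi\rtimes W_F$, where $W_F$ is the Weil group.

Let $w\in c(d)$, and let $E_w$ be the corresponding irreducible representation of $\hat G_\phi$. For $n$ sufficiently divisible, the normalized Weil structure of $\IC_w$ corresponds to a scalar action of $\Phi^n$ on $E_w$. Choose $E$ and $i$ such that $E_w$ occurs in $E_i^\phi$. On the latter, $y^n$ acts by $q^{ni/2}$. So the scalar is $1$ by Corollary \ref{mult}. It follows that $\Sat_\fa$ corresponds to the representations which are trivial on an open subgroup of finite index in $W_F$. These form the semi-simple category $\Rep(\LG_\phi)$.

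Finally let $V\in\Rep(\LG)$. Then $\gr_i\cZ(V)$ corresponds to $V_i^\phi$. On this space $y$ acts by $q^{i/2}\Phi$, and $\gamma\in I$ acts by $\gamma$ in view of Proposition \ref{extension} i). After twisting by $(\frac i2)$ and summing over $i$, we obtain the restriction of $V$ to $\LG_\phi$, compatibly with tensor products. The monodromy operator is $N=e$. Every object of $\Rep(\LG_\phi)$ is a direct summand of such a restriction, so the commutativity constraint is unique.
\end{proof}

\section{The Satake isomorphism}

We prove Theorem C and then describe two cases more concretely.

\begin{proof}[Proof of Theorem C]
We now have $R_L=\cO(\hat G_\phi\Phi)^{\hat G_\phi}$, and the second morphism in \eqref{twomaps} factors as
\[C\longrightarrow\Spec R_L\longrightarrow Y.\]
The images of the generic elements $z\Phi$ contain a dense open subset of $Y$. By Lemma \ref{conjugacy}, the fibers of $\Spec R_L\to Y$ over them are single points. Both schemes are reduced and of characteristic $0$. So the morphism is an isomorphism over a dense open subset $Y'\subset Y$.

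The preimage of $Y'$ is dense in $C$. Indeed, $C\to Y$ factors through the equidimensional group of coinvariants $C_\Phi$, so it suffices to show that $C_\Phi\to Y$ has finite fibers. Let $n$ be the order of $\Phi$ in $\tilde H$. The class of $(z\Phi\phi(q^{-1/2}))^n$ determines the norm of $z$ up to finitely many choices, and the norm $C_\Phi\to C$ has finite kernel.

Let $z$ lie in this preimage, and let $f\in R_L$. There are $r,r'\in R$ with $rf=r'$ in $R_L$ and $r(z)\neq0$. By Lemma \ref{linear},
\[r(z)\,T(f)(z)=r'(z)\,T(1)(z)=r(z)\,f(z\Phi)\,T(1)(z).\]
By density, $T(f)(z)=f(z\Phi)\,T(1)(z)$ for all $z\in C$. Taking $f=\chi_{\cA^I}$ gives the formula of the theorem. The assertions on $\tau_\one$ follow from Lemmas \ref{linear} and \ref{duflo} iv).

Thus $f\mapsto T(f)/T(1)$ is an injective algebra homomorphism from $R_L$ to $\Ql[\Lambda_M]^{W_0}$. By Lemma \ref{duflo} iii) and Proposition \ref{group} i), the image of $\cS^{-1}\circ T$ is spanned by the $\tau_{\IC_w}$ for all $\sigma$-fixed $w\in W(\fa)$ with $a(w)=\nu$. This span is an ideal of $\cH_\fa$, by \S\ref{cells} a) and Lemma \ref{duflo} i). It therefore contains $\cH_\fa\cdot\tau_\one$, which proves surjectivity.
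\end{proof}

\begin{cor}
Let $G$ be an inner form of a split group, and let $\fa$ have defect $0$. Then $\IC_w$ is negligible if and only if its open orbit has no $k$-rational point. The remaining simple objects $\IC_\lambda$ are indexed by $\lambda\in W_0\backslash\Lambda_M$, and $\IC_\lambda$ corresponds to the irreducible representation $E_\lambda$ of $\hat G_\phi$ with extreme weight $\lambda$. Over $\bar k$,
\[\IC_\lambda\star\IC_\mu\;\simeq\;\bigoplus_\kappa\Hom_{\hat G_\phi}(E_\kappa,E_\lambda\otimes E_\mu)\otimes\IC_\kappa\;\oplus\;\mathcal N,\]
where $\mathcal N$ is a sum of shifts of negligible sheaves.
\end{cor}
\begin{proof}
Here $\Phi$ acts trivially on $\hat G_\phi$, so every element of $c(d)$ is $\sigma$-fixed. The first assertion follows from Lemma \ref{duflo} i), iv) and Lang's theorem. The group $C$ is the centralizer in $\hat G_\phi$ of its maximal torus $C^\circ$. By the triangularity of the Satake transform \cite{HRo}, the extreme weights of $\cS(\tau_{\IC_\lambda})$ form the orbit $W_0\lambda$. Now apply Theorem C, Theorem B and \eqref{bound}.
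\end{proof}

\begin{rmk}
The smallest case of positive defect is the unramified group $\on{SU}_3$. Here $W$ has type $\tilde A_2$, the automorphism $\sigma$ exchanges $s_1$ and $s_2$, and $\nu=3$. The vertex with $W_\fa=\{1,s_0\}$ is special of defect $2$, and $d=s_0s_1s_2s_1s_0$. So the unit $\one$ is supported on a Schubert variety of dimension $4$. Since $G$ is quasi-split, $\phi$ is trivial and $\Sat_\fa\simeq\Rep(\LG)$, as for the hyperspecial vertex.
\end{rmk}

\appendix
\section{Centralizers}\label{app}

\begin{lem}\label{connected}
The group $\hat G_\phi/Z(H)$ is connected.
\end{lem}
\begin{proof}
By \eqref{conn}, its component group is that of the centralizer of $e$ in the connected adjoint group $H/Z(H)$. It depends only on the adjoint group of $G$. Weil restriction replaces the pair $(H,e)$ by a product of copies of itself. So we may assume that $G$ is absolutely simple.

If $G$ is quasi-split, then $e=0$. The other groups and their anisotropic kernels are listed in \cite[\S4]{Ti}. As $e$ is principal in $\hat M$, one reads off the following table. Here $D$ is a division algebra of index $r$, the letter q marks a unitary group over a quaternion algebra, and (u), (r) indicate an unramified or ramified quadratic extension.

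{\small\[
\begin{array}{l|l|l|l}
G&\fh&e&\Lie\hat G_\phi\\\hline
\SL_n(D)&\mathfrak{sl}_{nr}&(r^n)&\mathfrak{sl}_n\\
\on{SU}_{2n}\text{ (u)}&\mathfrak{sl}_{2n}&(2,1^{2n-2})&\mathfrak{gl}_{2n-2}\\
\on{SU}_{2n}\text{ (r)},\ \on{SO}_{2n+1}&\mathfrak{sp}_{2n}&(2,1^{2n-2})&\mathfrak{sp}_{2n-2}\\
\on{SO}_{2n}&\mathfrak{so}_{2n}&(3,1^{2n-3})&\mathfrak{so}_{2n-3}\\
C_{2n}^{\rm q},\ {}^2D_{2n+1}^{\rm q}\text{ (r)}&\mathfrak{so}_{4n+1}&(2^{2n},1)&\mathfrak{sp}_{2n}\\
C_{2n+1}^{\rm q},\ {}^2D_{2n+2}^{\rm q}\text{ (r)}&\mathfrak{so}_{4n+3}&(3,2^{2n})&\mathfrak{sp}_{2n}\\
{}^1D_{2n}^{\rm q}&\mathfrak{so}_{4n}&(2^{2n})&\mathfrak{sp}_{2n}\\
{}^2D_{2n+1}^{\rm q}\text{ (u)}&\mathfrak{so}_{4n+2}&(2^{2n},1^2)&\mathfrak{sp}_{2n}\times\mathfrak{so}_2\\
{}^2D_{2n+2}^{\rm q}\text{ (u)}&\mathfrak{so}_{4n+4}&(3,2^{2n},1)&\mathfrak{sp}_{2n}\\
{}^1D_{2n+3}^{\rm q}&\mathfrak{so}_{4n+6}&(5,2^{2n},1)&\mathfrak{sp}_{2n}\\
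{}^1E_6&\mathfrak e_6&2A_2&\mathfrak g_2\\
E_7&\mathfrak e_7&(3A_1)''&\mathfrak f_4
\end{array}\]}%
In every row, the component group in the adjoint group is trivial by \cite[\S6.1 and \S8.4]{CM}.
\end{proof}

We call $x\in\tilde H$ \emph{generic} if $\Ad(x)$ has no eigenvalue $q^{j/2}$ on $\fh$ with $0<|j|\leq2\dim\fh+2$.

\begin{lem}\label{conjugacy}
Let $\psi,\psi'\colon\SL_2\to H$ be centralized by semi-simple elements $x,x'\in H\Phi$, respectively. Suppose that $x\psi(q^{-1/2})$ and $x'\psi'(q^{-1/2})$ are $H$-conjugate, and that $x$ is generic. Suppose also that $x'$ is generic, or that $\psi'$ is conjugate to $\psi$. Then the pairs $(x,\psi)$ and $(x',\psi')$ are $H$-conjugate.
\end{lem}
\begin{proof}
We may assume that $x\psi(q^{-1/2})=x'\psi'(q^{-1/2})=s$. The nilpotent elements $N,N'$ of $\psi,\psi'$ lie in the eigenspace $\mathfrak v=\{X\in\fh\,|\,\Ad(s)X=q^{-1}X\}$. As $x$ is generic, $\fh^s$ and $\mathfrak v$ are the subspaces of weight $0$ and $2$ in the $\SL_2$-module $\fh^x$. So $[\fh^s,N]=\mathfrak v$, and the $Z_H(s)$-orbit of $N$ is open in $\mathfrak v$.

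If $x'$ is generic, the same holds for $N'$. Suppose instead that $N'\in H\cdot N$. The intersection $H\cdot N\cap\mathfrak v$ is locally closed and dense in $\mathfrak v$, hence open. Taking tangent spaces at $N'$ gives $\mathfrak v=[\fh,N']\cap\mathfrak v=[\fh^s,N']$. So the orbit of $N'$ is again open.

In both cases we may therefore assume that $N=N'$. By Kostant's theorem, a unique element $u$ of the unipotent radical of $Z_H(N)$ conjugates $\psi|_{\Gm}$ to $\psi'|_{\Gm}$, and then $\psi$ to $\psi'$. As $s$ centralizes both cocharacters, uniqueness gives $sus^{-1}=u$. Hence $u$ also conjugates $x$ to $x'$.
\end{proof}

\end{document}
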